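\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary*}{Corollary}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}
\title[Homotopy types of smooth varieties]{A note on the homotopy
types of simply connected smooth algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Logarithmic classes}
The cohomology ring of a smooth algebraic variety contains a subring
in which products can be computed pointwise. Let $U$ be a connected
smooth complex algebraic variety, not necessarily complete. By the
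theorems of Nagata and Hironaka, $U=X\setminus D$, where $X$ is
smooth and complete and $D$ is a divisor with simple normal
crossings. We use the following results of Deligne (see
\cite{Deligne}, \cite{PS}).

(i) The groups $H^k(U,\Q)$ carry mixed Hodge structures with
polarizable graded pieces, and the cup product is a morphism of mixed
Hodge structures.

(ii) There is a canonical splitting
$H^k(U,\C)=\bigoplus I^{p,q}_k$ of the Hodge and weight filtrations
such that $I^{p,q}_k\cdot I^{p',q'}_{k'}\subseteq
I^{p+p',q+q'}_{k+k'}$. If $I^{p,q}_k\ne0$, then
\begin{equation}\label{E:range}
p\le k\,,\qquad q\le k\,,\qquad p+q\ge k\,.
\end{equation}

(iii) Global sections of $\Omega^k_X(\log D)$ are closed, and taking
the cohomology class is an isomorphism
$$H^0(X,\Omega^k_X(\log D))\simeq F^kH^k(U,\C)=
\bigoplus_q I^{k,q}_k\,.$$

We call the elements of $F^kH^k(U,\C)$ \emph{logarithmic classes}.
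They do not depend on the choice of $X$. By (iii), a product of
logarithmic classes is zero if and only if the wedge product of the
corresponding forms vanishes identically on $U$. We denote by
$\delta$ the operator which multiplies $I^{p,q}_k$ by $p$. By (ii) it
is a derivation of the algebra $H^*(U,\C)$.

Morgan \cite{Morgan} extended the mixed Hodge structure to the
minimal model of $U$ and deduced that some finite complexes are not
homotopy equivalent to smooth varieties. For a simply connected
finite complex, his condition is that the minimal model should carry
a mixed Hodge structure, compatible with the product and the
differential, which satisfies \eqref{E:range} on cohomology. Every
formal complex passes this test: its bigraded model \cite{HS} is a sum
of Tate structures for which $H^k$ has type $(k,k)$, exactly as for
the complement of a hyperplane arrangement. The further restrictions
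found in \cite{Arapura}, \cite{KM}, \cite{DPS} come from the
fundamental group. As far as we know, the following two questions
have remained open.

1) Is Morgan's condition sufficient for a simply connected finite
complex to have the rational homotopy type of a smooth variety?

2) Is every simply connected compact K\"ahler manifold homotopy
equivalent to a smooth variety?

If the variety is required to be projective, the second question was
answered negatively by Voisin \cite{Voisin}. Open varieties have more
freedom, because $H^k$ need not have weight $k$. We show that the
answer to both questions is negative, already on the level of
rational cohomology rings.

\section{Blowing up a point forces purity}
\begin{theorem}\label{T:purity}
Let $N$ be a closed connected oriented manifold of dimension
$2n\ge6$ such that $H^k(N,\Q)\ne0$ for some $0<k<n$. Let
$M=N\,\#\,\CP^n$, where $\CP^n$ has either orientation. If $U$ is a
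smooth complex algebraic variety of any dimension and
$H^*(U,\Q)\simeq H^*(M,\Q)$ as graded rings, then for every $j$ the
Hodge structure on $H^j(U,\Q)$ is pure of weight $j$ and polarizable.
\end{theorem}

\begin{corollary*}
Let $N$ be a closed connected oriented manifold of dimension
$2n\ge6$, and suppose that $b_k(N)$ is odd for some odd $k$. Then no
smooth complex algebraic variety has the rational cohomology ring of
$N\,\#\,\CP^n$. In particular, this holds for the simply connected
manifold
$$(S^3\times S^5)\,\#\,\CP^4\,,$$
which satisfies Morgan's condition.
\end{corollary*}

Indeed, $k\ne n$ because a nondegenerate skew form has even rank, so
by Poincar\'e duality we may assume $k<n$. Then
Theorem~\ref{T:purity} applies, while a pure Hodge structure of odd
weight has even dimension. The displayed manifold satisfies Morgan's
condition since a connected sum of simply connected formal manifolds
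is formal (see \cite[Chapter 3]{FOT}).

The proof of Theorem~\ref{T:purity} rests on a property of logarithmic
classes which abstract mixed Hodge structures do not have.

\begin{lemma}\label{L:ann}
Let $x$ be a nonzero holomorphic $k$-form on a connected complex
manifold, and let $c_0,\dots,c_k$ be holomorphic forms of any degrees
such that $x\wedge c_i=0$ for all $i$. Then
$c_0\wedge\dots\wedge c_k=0$. Consequently, the same statement holds
for logarithmic classes of a connected smooth variety.
\end{lemma}
\begin{proof}
The set of points where $x\ne0$ is dense, so it suffices to work in
the exterior algebra of the cotangent space at such a point. Let $J$
be the annihilator of $x$ in this algebra. It is a homogeneous ideal.

Suppose that $b$ is homogeneous and $bJ^s=0$ for some $s\ge1$, and let
$\iota$ be the contraction with a tangent vector. We claim that
$(\iota b)J^{s+1}=0$. For homogeneous $u_0,\dots,u_s\in J$ we have
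$$0=\iota(bu_1\cdots u_s)=(\iota b)u_1\cdots u_s+
\sum_{j=1}^s\pm\, bu_1\cdots(\iota u_j)\cdots u_s\,.$$
After multiplication by $u_0$, each term of the sum contains $b$ and
$s$ factors from $J$, and so vanishes. This proves the claim.

We start from $xJ=0$. Suitable $k$ contractions turn $x$ into a
nonzero scalar, and therefore $J^{k+1}=0$. The statement about
logarithmic classes follows from (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:purity}]
The variety $U$ is connected since $H^0(U,\Q)=\Q$. Identify
$H^*(U,\C)$ with $H^*(M,\C)$, and let $e\in H^2(M,\Q)$ be the
generator coming from $\CP^n$. Then
$$H^2(M,\C)=\C e\oplus H^2(N,\C)\,,\qquad e^n\ne0\,,$$
and $e$ annihilates $H^j(N,\C)$ for $j>0$. The group $H^{2n}(U,\Q)$
has dimension one, so it has type $(m,m)$ for some integer $m$. By
\eqref{E:range}, $n\le m\le 2n$.

We first show that $n$ divides $m$. Write
$$\delta e=ae+v\,,\qquad \delta x=\ell(x)e+Bx\quad
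(x\in H^2(N,\C))\,,$$
where $a,\ell(x)\in\C$ and $v,Bx\in H^2(N,\C)$. For
$z=\alpha e+x$, the equality $nz^{n-1}\delta z=\delta(z^n)=mz^n$ reads
$$n\alpha^{n-1}(a\alpha+\ell(x))e^n+nx^{n-1}(\alpha v+Bx)=
m(\alpha^ne^n+x^n)\,.$$
Compare the coefficients of $\alpha^n$ and $\alpha^{n-1}$. Since
$n\ge3$, we get $m=na$ and $\ell=0$. Thus $\delta$ preserves
$H^2(N,\C)$ and acts by $a$ on the quotient of $H^2(M,\C)$ by this
subspace. The eigenvalues of $\delta$ are integers, so $a\in\Z$. Hence
$m=2n$ or $m=n$.

Poincar\'e duality on $M$ and (ii) show that $I^{p,q}_j\ne0$ implies
$I^{m-p,m-q}_{2n-j}\ne0$. We apply \eqref{E:range} to both spaces.

1) Let $m=2n$. Then $p\le j$ and $2n-p\le 2n-j$, so $p=j$ and all
cohomology classes of $U$ are logarithmic. Take a nonzero
$x\in H^k(N,\C)$ with $0<k<n$. We have $xe=0$, and
Lemma~\ref{L:ann} gives $e^{k+1}=0$. This is impossible because
$k+1\le n$.

2) Let $m=n$. Then $p+q\ge j$ and $2n-p-q\ge 2n-j$, so $p+q=j$. Thus
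$H^j(U,\Q)$ is pure of weight $j$, and it is polarizable by (i).
\end{proof}

\section{K\"ahler manifolds}
Compact K\"ahler manifolds are formal \cite{DGMS} and their odd Betti
numbers are even. To treat them we use the polarizations provided by
Theorem~\ref{T:purity}.

\begin{theorem}\label{T:kahler}
For every $n\ge8$ there is a simply connected compact K\"ahler
manifold of complex dimension $n$ whose rational cohomology ring is
not isomorphic to that of any smooth complex algebraic variety,
complete or not.
\end{theorem}

Three ingredients of the construction are taken from \cite{Voisin}: a
torus with an endomorphism that excludes polarizations, the four
subtori which record this endomorphism, and the use of Kummer
manifolds to remove the fundamental group. The idea of recognizing
Hodge substructures from the ring alone also appears there, where it
is attributed to Deligne. Since we have no Hodge index theorem at our
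disposal, we shall place the endomorphism in the third cohomology
group.

Let $f=t^4+t+1$. This polynomial has no real roots. It is irreducible
modulo $2$, and modulo $3$ it has an irreducible cubic factor, so its
Galois group is $S_4$. Hence the field $F=\Q[t]/(f)$ is totally
imaginary and has no quadratic subfield. The next lemma is a form of
Voisin's observation.

\begin{lemma}\label{L:torus}
A polarizable rational Hodge structure $V$ of dimension $4$ and odd
weight has no endomorphism with characteristic polynomial $f$.
\end{lemma}
\begin{proof}
Suppose that it has one. Then the algebra $R$ of endomorphisms of the
Hodge structure contains $F$. As $\dim_FV=1$, the field $F$ is its own
commutant in $\End_\Q V$. So the commutant $C$ of $R$ lies in $F$. It
is therefore the center of $R$, and it equals $\Q$ or $F$.

The projectors of the Hodge decomposition commute with $R$ and thus
belong to $C\otimes\C$. In odd weight this decomposition has at least
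two nonzero summands, so $C\ne\Q$. Hence $C=F$.

A polarization defines an anti-involution $r\mapsto r'$ of $R$ with
$\Tr_V(rr')>0$ for $r\ne0$. It preserves the center $F$ and acts on it
trivially, because $F$ has no quadratic subfield. So the trace form of
$F$ is positive definite and $F$ is totally real, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:kahler}]
Fix an isomorphism of $\R$-algebras $F\otimes\R\simeq\C^2$. Let $T$ be
the quotient of $\C^2$ by the lattice $\Z[t]/(f)$, and let $\varphi$ be
the endomorphism of $T$ given by multiplication by $t$. The
characteristic polynomial of $\varphi^*$ on $V=H^1(T,\Q)$ is $f$. In
$A=T\times T$ consider the subtori
$$A_0=A\,,\quad A_1=T\times0\,,\quad A_2=0\times T\,,$$
$$A_3=\{(x,x)\}\,,\quad A_4=\{(x,\varphi(x))\}\,,\quad A_5=\{0\}\,.$$

Let $E$ be an elliptic curve and let $K$ be the Kummer manifold of
$A\times E$, that is, the quotient by $\pm1$ of the blowup of
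$A\times E$ at its $2$-torsion points. It is a simply connected compact
K\"ahler manifold of dimension $5$ (see \cite{Spanier},
\cite{Voisin}). The involution acts by $(-1)^j$ on
$H^j(A\times E,\Q)$. Thus $K$ has no rational cohomology in odd degrees,
and all classes in $H^2(A\times E,\Q)$ descend to $K$. Choose $y\in E$
with $2y\ne0$. The submanifold $A\times\{y\}$ is disjoint from its
negative, so it gives an embedding $A\subset K$. The restriction
$H^2(K,\Q)\to H^2(A,\Q)$ is surjective.

Put $W=K\times\CP^{n-5}$, choose distinct points
$p_0,\dots,p_5\in\CP^{n-5}$, and let $M$ be the blowup of $W$ along the
six disjoint submanifolds $A_i\times\{p_i\}$. It is a simply connected
compact K\"ahler manifold of dimension $n$.

We describe its rational cohomology. Let $e_i$ be the class of the
$i$-th exceptional divisor. For $\gamma\in H^*(A_i)$, denote by
$\gamma e_i$ the Gysin image of the pullback of $\gamma$ to this
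divisor, and put $\gamma e_i^s=(\gamma e_i)\cdot e_i^{s-1}$. All centers
have codimension at least $4$, so the blowup formula gives
\begin{equation}\label{E:blowup}
H^j(M)=H^j(W)\oplus\bigoplus_{i=0}^5\,\bigoplus_{s\ge1}
H^{j-2s}(A_i)\,e_i^s\qquad(j\le6)\,,
\end{equation}
where each map $\gamma\mapsto\gamma e_i^s$ is injective. For
$\beta\in H^*(W)$ we have
$$\beta\cdot\gamma e_i^s=(\beta|_{A_i}\gamma)e_i^s\,,\qquad
\gamma e_i^s\cdot\gamma'e_i^{s'}=(\gamma\gamma')e_i^{s+s'}\,,$$
and classes supported on different exceptional divisors have zero
product.

Suppose that a smooth variety has the rational cohomology ring of $M$.
The center $A_5\times\{p_5\}$ is a point, so $M$ is the connected sum of
a compact K\"ahler manifold and $\overline{\CP}{}^n$. By
Theorem~\ref{T:purity}, each $H^j(M,\Q)$ acquires a polarizable Hodge
structure of weight $j$, compatible with products. In the rest of the
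proof we refer only to these Hodge structures. A rational subspace of
$H^j(M,\Q)$ is a Hodge substructure if and only if its complexification
is preserved by $\delta$.

We claim that the $e_i$ are Hodge classes. Fix $i$ and write
$\delta e_i=\beta+\sum_ja_je_j$ with $\beta\in H^2(W,\C)$. Let $h$ be the
hyperplane class of $\CP^{n-5}$. Then $he_j=0$ for all $j$. Applying
$\delta$ to $he_i=0$ gives $h\beta+e_i\,\delta h=0$. The two terms lie
in different summands of \eqref{E:blowup}, so $h\beta=0$, and
$\beta=0$ by the K\"unneth formula. For $j\ne i$, applying $\delta$ to
$e_ie_j=0$ now gives $a_je_j^2+e_i\,\delta e_j=0$, and in the same way
$a_j=0$. Thus $\Q e_i$ is a Hodge substructure, which proves the claim.

It follows that
$$H=\bigcap_{i\ge1}\ker\bigl(e_i\colon H^3(M)\to H^5(M)\bigr)
=H^1(A)\,e_0$$
is a Hodge substructure. For $1\le i\le4$, so is
$$B_i=\ker\bigl(e_i\colon H^2(M)\to H^4(M)\bigr)=
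\{\beta\in H^2(W):\beta|_{A_i}=0\}\oplus\bigoplus_{j\ne i}\Q e_j\,.$$
The restriction $H^2(W)\to H^2(A_i)$ factors through the surjection
$H^2(W)\to H^2(A)$. Therefore
$$e_0^2B_i=\ker\bigl(H^2(A)\to H^2(A_i)\bigr)\,e_0^2\oplus\Q e_0^3\,.$$
Let $H_i\subset H$ be the kernel of the morphism of Hodge structures
$$H\to\Hom\bigl(H,\,H^6(M)/e_0^2B_i\bigr)$$
given by multiplication. A class $\gamma e_0$ lies in $H_i$ if and only
if $(\gamma\gamma')|_{A_i}=0$ for all $\gamma'\in H^1(A)$. Since
$H^1(A)\to H^1(A_i)$ is surjective and $H^*(A_i)$ is an exterior algebra
on four generators, this means that $\gamma|_{A_i}=0$. So, under the
identification $H\simeq H^1(A)=V\oplus V$,
$$H_1=0\oplus V\,,\qquad H_2=V\oplus0\,,$$
$$H_3=\{(-\gamma,\gamma)\}\,,\qquad
H_4=\{(-\varphi^*\gamma,\gamma)\}\,.$$

Hence $H=H_2\oplus H_1$ as Hodge structures, and $H_3$, $H_4$ are the
graphs of morphisms of Hodge structures $g_3,g_4\colon H_1\to H_2$, with
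$g_3$ invertible. Then $g_3^{-1}g_4=\varphi^*$ is an endomorphism of the
polarizable Hodge structure $H_1$ of weight $3$. This contradicts
Lemma~\ref{L:torus}.
\end{proof}

\section{Some remarks}
Morgan's condition stays insufficient however highly connected the
complex is. Given $r\ge1$, put
$$a=r+1\,,\quad b=r+2\,,\quad k=2r+1\,,\quad s=k+1\,,\quad d=2abs\,.$$
Consider the graded commutative $\Q$-algebra with generators $u,v,x,y$
of degrees $2a$, $2b$, $k$, $d-k$ and relations
$$uv=ux=uy=vx=vy=0\,,\qquad u^{bs}=v^{as}=xy\,.$$
It is finite dimensional, $xy\ne0$, and it is the cohomology ring of a
formal $2r$-connected finite complex (see \cite{FHT}). Suppose that it
is the cohomology ring of a smooth variety. Each of the four generators
spans the whole component of its degree, so they have types
$(\alpha,\alpha)$, $(\beta,\beta)$, $(\xi,\xi)$, $(\eta,\eta)$ with
$\alpha bs=\beta as=\xi+\eta$. As $a$ and $b$ are coprime, $a$ divides
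$\alpha$, and \eqref{E:range} leaves $\alpha=a$ or $\alpha=2a$. The
degrees of $x$ and $y$ are odd, so \eqref{E:range} also gives
$\xi+\eta>d/2$. Thus $\alpha=2a$ and $\xi+\eta=d$, whence $\xi=k$. So
$u$ and $x$ are logarithmic classes with $xu=0$ and $u^{k+1}\ne0$,
contrary to Lemma~\ref{L:ann}.

The same lemma restricts dual complexes. Let $\pi$ be a projective
semistable family over a disc with connected fibers $X_t$, and let
$\Gamma$ be the dual complex of $X_0$. The ring $H^*(\Gamma,\C)$ is the
weight zero part of $H^*(X_0,\C)$, and it injects into
$\Gr_F^0H^*(X_0,\C)=H^*(X_0,\cO)$. The sheaves $R^j\pi_*\cO$ are locally
free and commute with base change (for these facts see \cite{PS}).
After the disc is shrunk, the total space retracts onto $X_0$, so a
basis of $H^j(\Gamma,\C)$ gives sections of $R^j\pi_*\cO$. They are
independent at $0$ and hence near $0$. Thus $H^*(\Gamma,\C)$ is a subring
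of $H^*(X_t,\cO)$ for small $t\ne0$, and the latter ring is conjugate to
the ring of holomorphic forms on $X_t$. The conclusion of
Lemma~\ref{L:ann} therefore holds in $H^*(\Gamma,\C)$. For example,
$\Gamma$ is never homotopy equivalent to $S^2\vee\CP^3$.

For $1$-forms, the use of pointwise relations goes back to the
Castelnuovo--de Franchis theorem, whose logarithmic version underlies
\cite{Arapura} and \cite{DPS}. The failure of a cohomology ring to embed
in an exterior algebra also serves as an obstruction in the metric
theory of Berdnikov and Manin \cite{BM}, where connected sums of
projective spaces are among the examples.

We have not characterized the homotopy types of smooth varieties, and
our obstruction, like Morgan's, does not see torsion. This suggests a
further question. Is every simply connected finite complex with finite
reduced homology groups homotopy equivalent to a smooth complex
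algebraic variety?

\end{document}
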